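# The log canonical threshold is not a topological invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct isolated hypersurface singularities in $\mathbb C^{15}$ that have the same embedded topological type and different log canonical thresholds. This answers a question of Budur. One topological type can carry arbitrarily many thresholds, even among germs of equal multiplicity. In some higher dimension, a rational singularity has the same embedded topological type as one that is not log canonical.

## 1. Introduction

The log canonical threshold $\operatorname{lct}(f)$ of a germ $f:(\mathbb C^N,0)\to(\mathbb C,0)$ is the supremum of the $c$ for which $|f|^{-2c}$ is integrable near $0$. The embedded topological type of $f$ is the homeomorphism type of the germ $(\mathbb C^N,f^{-1}(0),0)$. Budur [B, §1.6] asked:

> Can one find an example of two reduced hypersurface singularity germs in $\mathbb C^n$ that are embedded-topologically equivalent but have different log canonical thresholds?

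McLean [Mc, §1] raises the same question for isolated singularities, alongside Zariski's multiplicity question.

**Previous results.** The threshold is a topological invariant of plane curves. It is also one for weighted homogeneous isolated singularities in $\mathbb C^3$, because their weights are [Sae]. It is constant in $\mu$-constant families (Varchenko [V]) and is a bi-Lipschitz invariant (Bivià-Ausina and Fukui [BF]). McLean [Mc] proved that it is determined by the link as a *contact* submanifold of the sphere.

In the other direction, two 2026 preprints of OpenAI [O1, O2] give counterexamples to Zariski's multiplicity conjecture. The germs of [O1] contain six common cubes as Thom–Sebastiani summands, so both are rational and have threshold $1$. The theorem of [O2] concerns multiplicity only. To my knowledge Budur's question has remained open.

**Theorem A.** *Let $N\ge15$, $m\ge2$ and $d\ge1$. There are polynomials $f_1,\dots,f_m$ on $\mathbb C^N$, each with an isolated singularity at $0$, such that:*

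1. *their links are smoothly isotopic in $S^{2N-1}$, so they have the same embedded topological type;*
2. *they have the same multiplicity and the same $d$-jet at $0$;*
3. *their log canonical thresholds are pairwise different.*

*For $N=15$ one can take*
$$\operatorname{lct}(f_i)=\frac{1536}{1547}+\frac{11}{1547\,\kappa_i}$$
*for any distinct, sufficiently large integers $\kappa_1,\dots,\kappa_m$.*

**Theorem B.** *For some $N$ there are isolated singularities $g_1,g_2$ on $\mathbb C^N$ with smoothly isotopic links such that $g_2^{-1}(0)$ is a rational singularity and $\operatorname{lct}(g_1)<1$. Thus the embedded topological type determines neither rationality nor log canonicity.*

Dimensions $3\le N\le14$ are not settled here.

**Method.** The strategy resembles that of Campesato's work on weights as arc-analytic invariants [C]. When the variables are not separated, Thom–Sebastiani formulas are unavailable. Campesato instead writes his invariant as a sum over weighted homogeneous pieces, reduces to the combinatorics of Brieskorn polynomials, and arrives at a linear system for multiplicities. His system has a unique solution, which proves invariance.

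We make the analogous reduction for the integral Seifert form. Here the linear system has a kernel (§3), and we turn a kernel vector into a counterexample. We build a polynomial that is singular along many lines, with prescribed Brieskorn transversal forms, and perturb it at order $k_j$ along the $j$-th line (§4). The threshold, read from a Newton polyhedron, sees only $k_0$ (§5). The Seifert form is a sum over all the lines (§6), and the linear relation allows us to permute the orders without changing it.

Such perturbations go back to Yomdin [Y]. Proposition 6.1 is a counterpart, for integral Seifert forms, of the formulas of Siersma [Si] and Saito [S1] for monodromy and spectrum. The arithmetic in §3 follows the local–global outline of [O1]: compare characters, remove real eigenvalues by two extra variables, cancel determinants, and apply strong approximation. We apply it to an additive relation instead of a multiplicative one. No result of [C], [O1] or [O2] is assumed.

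## 2. Conventions and quoted results

A *form* is a finitely generated free $\mathbb Z$-module with a unimodular bilinear pairing $L$, not necessarily symmetric. Its *asymmetry* $\tau$ is defined by $L(b,a)=L(a,\tau b)$. It is an isometry, and every isomorphism of forms intertwines the asymmetries. The symbol $\oplus$ denotes a sum that is orthogonal in both orders.

For an isolated singularity $f$, let $L(f)$ be the Seifert form $\operatorname{lk}(a,b^+)$ on the Milnor lattice. In an even number of variables the monodromy is $T=\tau^{-1}$. Put
$$\Lambda_a=\mathbb Z^{\mathbb Z/a}/\mathbb Z(1,\dots,1),\qquad L(u,v)=\sum_i u_i(v_i-v_{i+1}).$$
Its asymmetry is minus the cyclic shift, and $\Lambda_2=\langle1\rangle$.

We use the following standard results.

**(F1)** [Sak] For sums in disjoint variables, $L(f+g)\cong\pm L(f)\otimes L(g)$. In particular $L(\sum x_i^{a_i})\cong\pm\bigotimes\Lambda_{a_i}$. The signs depend only on the numbers of variables.

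**(F2)** [D, Ka, Mi] For $N\ge4$, isolated singularities on $\mathbb C^N$ with isomorphic Seifert forms have smoothly isotopic links, and hence the same embedded topological type.

**(F3)** Hermitian forms over a CM field are isometric if they are isometric at all places (Landherr; [Sch, Ch. 10]). If $h$ is such a form, nondegenerate and indefinite at some real place, then the rational points of $SU(h)$ are dense in its finite adelic points [PR, Thm. 7.12].

**(F4)** Give the variables positive weights $w_i$, and suppose that the part $f_*$ of $f$ of lowest weight has weight $1$. Then $\operatorname{lct}(f_*)\le\operatorname{lct}(f)\le\sum w_i$ [DK; Ko, §8].

**(F5)** Suppose that for every face of the Newton polyhedron $\Gamma$ of $f$, including the unbounded faces and $\Gamma$ itself, the face polynomial has no critical point in the torus. If $c\le1$ and $(1,\dots,1)\in c\,\Gamma$, then $\operatorname{lct}(f)\ge c$ (Howald; [L, §9.3.C]).

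**(F6)** The smallest spectral number $\tilde\alpha(f)>0$ of an isolated singularity is additive for sums in disjoint variables [SS]. One has $\operatorname{lct}(f)=\min(1,\tilde\alpha(f))$ [Ko, §§9–10]. The singularity is rational if and only if $\tilde\alpha(f)>1$ [S2].

## 3. A linear relation among Brieskorn forms

Throughout, $n=14$. For $0\le\nu\le12$ put
$$B_\nu=x_1^{14}+\dots+x_\nu^{14}+x_{\nu+1}^2+\dots+x_{12}^2+x_{13}^{13}+x_{14}^{17}.$$
Let $\xi=\Lambda_{14}$ and $E=\Lambda_{13}\otimes\Lambda_{17}$. By (F1), $L(B_\nu)\cong\pm\,\xi^{\otimes\nu}\otimes E$, with a sign independent of $\nu$. For a polynomial $P$ with nonnegative integer coefficients, define the form $P(\xi)$ using $\oplus$ and $\otimes$.

**Proposition 3.1.** *There are polynomials $P_+,P_-$ with nonnegative integer coefficients, with $P_+$ monic of degree $12$ and $\deg P_-\le11$, such that*
$$P_+(\xi)\otimes E\cong P_-(\xi)\otimes E .$$

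*Proof.* Put
$$q=(X^2-1)(X-13),\qquad p=q\cdot(X^6-8X^5-13X^4+48X^3-13X^2-8X+1).$$
Write $p=p_+-p_-$ and $q=q_+-q_-$ by separating positive and negative coefficients, and set
$$P_+=p_+q_++p_-q_-,\qquad P_-=p_-q_++p_+q_-.$$
These have the required shape. Let $M_\pm=p_\pm(\xi)\otimes E$ and $Q_\pm=q_\pm(\xi)$.

*Step 1: Hermitian forms.* Consider any form $M=P(\xi)\otimes E$. The asymmetry of $P(\xi)$ has order dividing $14$. That of $E$ is annihilated by the cyclotomic polynomial $\Phi_{221}$, where $221=13\cdot17$. Hence $\zeta=1\otimes\tau_E$ is a power of $\tau$, and the eigenvalues of $\tau$ have orders $221a$ with $a\mid14$. None of these orders is a prime power, so
$$\det(1-\tau)=\pm1. \tag{1}$$

The space $M_{\mathbb Q}$ is the orthogonal sum of the spaces $\ker\Phi_{221a}(\tau)$, each a vector space over a cyclotomic field. The symmetric form
$$L(u,v)+L(v,u)=L(u,(1+\tau)v)$$
is nondegenerate and $\tau$-invariant. On each summand it is therefore the trace of a Hermitian form $h_a$. Isometries of $L$ over $\mathbb Q$ or $\mathbb Q_\ell$ are the same as collections of isometries of the $h_a$. The signatures of the $h_a$ are determined by the sesquilinear form $L(u,\bar v)$ on $M_{\mathbb C}$: they are the signatures of its Hermitian part on the eigenspaces of $\tau$.

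*Step 2: $M_+$ and $M_-$ have the same signatures.* Let $\omega=e^{\pi\mathrm i/14}$. The eigenvectors of the shift diagonalize the sesquilinear form on $\xi_{\mathbb C}$, with values $14(1-z)$ for $z^{14}=1$, $z\ne1$. After rescaling,
$$\xi_{\mathbb C}\cong\bigoplus_{|j|\le6}\langle\omega^j\rangle .$$
Put $\sigma=\sum_{|j|\le6}[\omega^j]$ in the group ring $\mathbb Z[\mu_{28}]$. Then $P(\xi)_{\mathbb C}$ is a sum of lines whose multiplicities are the coefficients of $P(\sigma)$. So it suffices to show that $p(\sigma)=0$.

This is a linear system in the coefficients of $p$, with one equation for each character $z\mapsto z^r$ of $\mu_{28}$. The value of $\sigma$ at this character is $\sigma_0=13$, or
$$\sigma_r=\frac{\sin(13\pi r/28)}{\sin(\pi r/28)}=\sin\frac{\pi r}2\,\cot\frac{\pi r}{28}-\cos\frac{\pi r}2\qquad(r\not\equiv0 \bmod 28).$$
For even $r$ the value is $13$ or $\pm1$, a root of $q$. For odd $r$ we may assume $r\equiv1\pmod4$, since $\sigma_r=\sigma_{-r}$. Then $\sigma_r=\cot\vartheta$ with $\cot7\vartheta=1$. So $\sigma_r$ is a root of
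$$\operatorname{Re}(X+\mathrm i)^7-\operatorname{Im}(X+\mathrm i)^7=(X+1)(X^6-8X^5-13X^4+48X^3-13X^2-8X+1).$$
Thus $p(\sigma)=0$.

*Step 3: the underlying modules.* Let $C=\mathbb Z/14$ act on $\xi$ through its asymmetry. Then $\xi$ is the sign twist of $I=\mathbb ZC/(\sum_{g\in C}g)$. Since $C$ is cyclic, $I$ is also isomorphic to the augmentation ideal. Tensoring the augmentation sequence with $I$ gives the second of the exact sequences
$$0\to\mathbb Z\to\mathbb ZC\to I\to0,\qquad 0\to I\otimes I\to(\mathbb ZC)^{13}\to I\to0.$$
By Schanuel's lemma, $\xi^{\otimes2}\oplus\mathbb ZC\cong\mathbb Z\oplus(\mathbb ZC)^{13}$ as modules. Also $\xi\otimes\mathbb ZC\cong(\mathbb ZC)^{13}$. In the split Grothendieck ring of $\mathbb ZC$-lattices we obtain
$$q([\xi])=12\,[\mathbb ZC]\,([\xi]-13)=0,$$
and hence $p([\xi])=0$. There are two consequences.

* The asymmetries of $Q_+$ and $Q_-$ have the same eigenvalues with multiplicity.
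* By the Krull–Schmidt theorem over $\mathbb Z_\ell C$, the modules $M_\pm\otimes\mathbb Z_\ell$ are $\tau$-equivariantly isomorphic for every prime $\ell$.

*Step 4: $M_+$ and $M_-$ are isometric over every $\mathbb Z_\ell$.* By Step 3 we may regard them as two unimodular pairings $L,L'$ on one $\mathbb Z_\ell$-module, with the same $\tau$. Let $\mathcal E$ be the ring of endomorphisms commuting with $\tau$. The $L$-adjoint is an involution $*$ on $\mathcal E$, and $L'(u,v)=L(u,\beta v)$ for a unit $\beta=\beta^*$ of $\mathcal E$. We must write $\beta=\gamma^*\gamma$.

The element $\zeta$ is central and $\zeta^*=\zeta^{-1}$. Since $\Phi_{221}(\zeta)=0$, both $1-\zeta$ and $\zeta-\zeta^*$ are units. Let $\mathfrak r$ be the radical of $\mathcal E$. Then $\mathcal E/\mathfrak r$ is a product of matrix algebras over finite fields.

On a pair of factors exchanged by $*$, every self-adjoint unit has the form $\gamma^*\gamma$. On a factor preserved by $*$, the involution is nontrivial on the centre, because $\zeta-\zeta^*$ is a unit. The same conclusion then holds, since nondegenerate Hermitian forms over a finite field are classified by rank. We may therefore assume that $\beta=1+\delta$, with $\delta=\delta^*\in\mathfrak r^i$ and $i\ge1$.

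The central element $\lambda=(1-\zeta)^{-1}$ satisfies $\lambda+\lambda^*=1$. Hence
$$(1-\lambda\delta)^*\,\beta\,(1-\lambda\delta)\equiv1\pmod{\mathfrak r^{2i}}.$$
Iterating, and using the completeness of $\mathcal E$, gives $\gamma$.

*Step 5: an integral isometry.* By Steps 2 and 4 and (F3), there is a rational isometry $\phi:M_{+,\mathbb Q}\to M_{-,\mathbb Q}$. Choose isometries $\phi_\ell:M_+\otimes\mathbb Z_\ell\to M_-\otimes\mathbb Z_\ell$, with $\phi_\ell=\phi$ for almost all $\ell$. The two forms in the proposition are
$$Y_+=(M_+\otimes Q_+)\oplus(M_-\otimes Q_-),\qquad Y_-=(M_-\otimes Q_+)\oplus(M_+\otimes Q_-).$$
The map $\Psi=(\phi\otimes1)\oplus(\phi^{-1}\otimes1)$ is a rational isometry from $Y_+$ to $Y_-$. Define $\Psi_\ell$ from $\phi_\ell$ in the same way.

Over $\overline{\mathbb Q}_\ell$, let $d_\mu$ be the determinant of $\phi^{-1}\phi_\ell$ on the $\mu$-eigenspace of $\tau$. The determinant of $\Psi^{-1}\Psi_\ell$ on the $\lambda$-eigenspace of $Y_+$ is
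$$\prod_\mu d_\mu^{\,\dim (Q_+)_{\lambda/\mu}-\dim (Q_-)_{\lambda/\mu}}=1,$$
by Step 3. So $(\Psi^{-1}\Psi_\ell)_\ell$ is a finite adelic point of the $\mathbb Q$-group $G=\prod_aSU(h_a)$ attached to $Y_+$.

The form $Y_+$ contains $\xi^{\otimes12}\otimes E$ as a summand, and every $28$th root of unity occurs in $\sigma^{12}$. The lines $\langle z\rangle$ and $\langle-z\rangle$ have the same asymmetry $z^2$ and opposite Hermitian parts. Hence every $h_a$ is indefinite.

By (F3) there is $g\in G(\mathbb Q)$ with
$$g(Y_+\otimes\mathbb Z_\ell)=\Psi^{-1}\Psi_\ell(Y_+\otimes\mathbb Z_\ell)\quad\text{for all }\ell .$$
Then $\Psi g$ maps $Y_+$ isometrically onto $Y_-$. ∎

## 4. The polynomials

Fix $m\ge2$. Choose an index set $\{0,\dots,J\}=I_1\sqcup\dots\sqcup I_m$ and integers $\nu_j$ such that
$$\sum_{j\in I_1}X^{\nu_j}=P_+,\qquad \sum_{j\in I_r}X^{\nu_j}=P_-\quad(2\le r\le m).$$
Number the indices so that $0\in I_1$ and $\nu_0=12$. Then $\nu_j\le11$ for $j\ge1$. By Proposition 3.1,
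$$\text{the } m \text{ forms }\ \bigoplus_{j\in I_r}L(B_{\nu_j})\ \text{ are isomorphic.} \tag{2}$$

Use coordinates $(x,y)\in\mathbb C^{14}\times\mathbb C$. Put $c_j(y)=(jy,0,\dots,0)\in\mathbb C^{14}$ and
$$H(x)=x_1^{11}x_{12}^3+x_2^{14}+\dots+x_{12}^{14}+x_{13}^{13}+x_{14}^{17},$$
$$R_j(u)=\begin{cases}u_1^{14}+\sum_{\nu_j<i\le12}u_i^2,&\nu_j\ge1,\\[2pt] \sum_{1\le i\le12}u_i^2,&\nu_j=0.\end{cases}$$

Let $D=20(J+1)$. By the Chinese remainder theorem there are polynomials $\theta_j(v)$ of degree less than $D$ with $\theta_j\equiv\delta_{ij}\pmod{(v-i)^{20}}$ for $0\le i,j\le J$. Choose $e>D$ with $e\equiv1\pmod{588}$. Define
$$F=yH(x)+y^e\sum_j\theta_j\!\left(\frac{x_1}y\right)R_j\bigl(x-c_j(y)\bigr)+\lambda_1\prod_j(x_1-jy)^{20}+\sum_{i=2}^{14}\lambda_ix_i^{20},$$
with generic nonzero constants $\lambda_i$. This is a polynomial, and
$$F(x,0)=\lambda_1x_1^D+\sum_{i\ge2}\lambda_ix_i^{20}.$$

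By Bertini's theorem, $\{F=0\}$ is smooth away from the lines $x=c_j(y)$. Generic smoothness of the projection to $y$ then gives:

**(G)** For small $y\neq0$, the only critical points of $F(\cdot,y)$ with critical value $0$ are among the $c_j(y)$.

For a vector $\mathbf k=(k_0,\dots,k_J)$ of integers greater than $D$, put
$$\psi=\sum_jy^{k_j}\theta_j(x_1/y),\qquad f_{\mathbf k}=F+\psi,\qquad F_t=F+t\psi .$$
For $y\ne0$ the construction gives
$$F_t(c_j(y)+u,\,y)\equiv ty^{k_j}+yH(c_j(y)+u)+y^eR_j(u)\pmod{(u)^{20}}. \tag{3}$$

Give $u$ the weights of $B_{\nu_j}$, normalized so that $B_{\nu_j}$ has weight $1$. All weights are at least $1/17$, so monomials in $(u)^{20}$ have weight greater than $1$. For $j\ge1$ the variable $u_{12}$ has weight $1/2$, so multiples of $u_{12}^3$ also have weight greater than $1$. Therefore
$$F_t(c_j(y)+u,\,y)=ty^{k_j}+g_{j,y}(u)+(\text{terms of weight}>1), \tag{4}$$
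where
$$g_{0,y}=y\,\bigl(H(u)+y^{e-1}u_1^{14}\bigr),$$
$$g_{j,y}=y\Bigl(y^{e-1}R_j(u)+\sum_{2\le i\le\nu_j}u_i^{14}+u_{13}^{13}+u_{14}^{17}\Bigr)\qquad(j\ge1).$$

**Lemma 4.1.** *For small $y\neq0$, the weighted homogeneous polynomial $g_{j,y}$ has an isolated singularity with Seifert form $L(B_{\nu_j})$. As $y$ goes once around $0$, the holonomy of its Milnor lattice is $T^{-1}$.*

*Proof.* The factor $y$ contributes $T^{-1}$ to the holonomy. It therefore suffices to show that $g_{j,y}/y$ has the stated form and trivial holonomy.

For $j\ge1$, the polynomial $g_{j,y}/y$ is obtained from $B_{\nu_j}$ by multiplying the variables by integral powers of $y$, because $14\mid e-1$. Both assertions follow.

For $j=0$, it is the sum of a fixed Brieskorn polynomial and the binary form
$$G_v=u_{12}^{14}+u_1^{11}u_{12}^3+vu_1^{14},\qquad v=y^{e-1}.$$
For small $v\neq0$ this form has distinct roots. Such binary forms make up a connected family, so the Seifert form is $L(B_{12})$. The Milnor fibre of the sum is homotopy equivalent to the join of the two Milnor fibres [Ok], naturally in $v$. So it remains to show that $588$ turns of $v$ act trivially on $H_1(\{G_v=1\})$.

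The curve $\{G_v=1\}$ is a cyclic cover of degree $14$ of $\mathbb P^1$ minus the roots of $z^{14}+z^3+v$. All meridians act by the same generator of the deck group. Three turns of $v$ induce the Dehn twist about a circle enclosing the three small roots. Since $\gcd(3,14)=1$, the preimage of this circle is a single separating circle.

The $14$th power of the twist lifts to the Dehn twist about that separating circle, which acts trivially on $H_1$. Hence $42$ turns act on $H_1$ as a deck transformation, and $42\cdot14=588$ turns act trivially. ∎

## 5. The thresholds

Put $c=\frac{12}{14}+\frac1{13}+\frac1{17}=\frac{1536}{1547}$.

**Proposition 5.1.** $\operatorname{lct}(f_{\mathbf k})=c+(1-c)/k_0$.

*Proof.* Write $k=k_0$ and $(a_1,\dots,a_{14})=(14,\dots,14,13,17)$. Give $y$ the weight $1/k$ and $x_i$ the weight $(1-1/k)/a_i$. These weights sum to $c+(1-c)/k<1$.

By (3) with $j=0$,
$$f_{\mathbf k}\equiv yH+y^k+y^ex_1^{14}\pmod{(x)^{20}}.$$
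Since $k>20$, monomials in $(x)^{20}$ have weight greater than $1$. So does $y^ex_1^{14}$. The part of lowest weight is thus $f_*=yH+y^k$, of weight $1$. By (F4) it remains to show that $\operatorname{lct}(f_*)\ge c+(1-c)/k$.

The $15$ exponent vectors of $f_*$ are linearly independent, so no face polynomial has a critical point in the torus. The vector $(1,\dots,1)$ is their linear combination with the following coefficients.

| monomial | $yx_1^{11}x_{12}^3$ | $yx_{12}^{14}$ | $yx_i^{14}$, $2\le i\le11$ | $yx_{13}^{13}$ | $yx_{14}^{17}$ | $y^k$ |
|---|---|---|---|---|---|---|
| coefficient | $1/11$ | $4/77$ | $1/14$ | $1/13$ | $1/17$ | $(1-c)/k$ |

The coefficients are positive and sum to $c+(1-c)/k$. Now apply (F5). ∎

## 6. The Seifert forms

Let $(M,L)$ be a form satisfying (1), and put $T=\tau^{-1}$. Define $S_k(M)$ to be the module of sequences $(a_l)_{l\in\mathbb Z}$ in $M$ with $a_{l+k}=Ta_l$, equipped with the pairing
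$$(a,b)\longmapsto\sum_{l=0}^{k-1}L(a_l,\;b_l-b_{l-1}).$$
By (1), the map $(a_l)\mapsto(a_l-a_{l-1})$ is an automorphism of this module. The construction $S_k$ respects isomorphisms and orthogonal sums.

**Proposition 6.1.** *There is an integer $k_*$, depending only on $F$, with the following property. Take any finite set of vectors $\mathbf k$ with all $k_j\ge k_*$. Then each $f_{\mathbf k}$ has an isolated singularity at $0$, and*
$$L(f_{\mathbf k})\cong L^{\rm out}\oplus\bigoplus_{j=0}^J\varepsilon\,S_{k_j}\bigl(L(B_{\nu_j})\bigr),$$
*where $L^{\rm out}$ is the same for all these vectors and $\varepsilon$ is a universal sign.*

Constants in the proof are chosen for all vectors in the finite set at once.

### 6.1. Regular functions

Call a smooth complex function $h$ on a compact manifold *regular* if $0$ is a regular value of $\operatorname{Re}(e^{-\mathrm i\vartheta}h)$ for every $\vartheta$. If there is a boundary, we require the same of the restriction to the boundary. At a point, the condition says that either $dh$ is onto, or $h\ne0$ and $d\arg h\neq0$.

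This condition is $C^1$-open. It holds at a point if it holds for the restriction to a submanifold through that point. A weighted homogeneous polynomial with an isolated singularity is regular on every sphere about $0$.

Put $W(h)=\{\operatorname{Re}h>0\}$. By Ehresmann's theorem, the sets $W(e^{-\mathrm i\vartheta}h)$ move by isotopy when $\vartheta$ varies, or when $h$ varies through regular functions.

A regular function on a sphere defines an open book, and $W(h)$ is the product of an open page and an interval. Its Seifert form is
$$L(a,b)=\operatorname{lk}(a,b^\pi),$$
where $b^\vartheta\subset W(e^{-\mathrm i\vartheta}h)$, for $0\le\vartheta\le\pi$, is a continuous family of cycles starting at $b$.

### 6.2. Critical points of the slices

**Lemma 6.2.** *There is $k_*$ such that the following holds when all $k_j\ge k_*$. Fix $\rho>0$. Let $y\neq0$ be sufficiently small, uniformly for $t\in[0,1]$, and let $x$ be a critical point of $F_t(\cdot,y)$ with $|x|\le\rho$. Unless $t=0$ and $x$ is one of the $c_j(y)$, we have*
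$$F_t(x,y)\neq0\quad\text{and}\quad\operatorname{Re}\frac{y\,\partial_yF_t}{F_t}(x,y)>0 .$$

*Proof.* At $x=c_j(y)$ with $t>0$, the value is $ty^{k_j}$ and the quotient equals $k_j$. We turn to the other critical points.

The only critical point of $F(\cdot,0)$ is $0$. So, for small $y$ and complex $t$ with $|t|<2$, the complete intersection $\{\partial_xF_t=0,\ |x|<\rho\}$ is finite and flat over $(y,t)$. Let $\Delta(v;y,t)$ be the characteristic polynomial of multiplication by $F_t$ on it. Its roots are the critical values, counted with Milnor numbers.

By (4), the Milnor number at $c_j(y)$ is $\mu_j=\mu(B_{\nu_j})$ for every $t$. Hence
$$\Delta=\Delta_1\cdot\prod_j(v-ty^{k_j})^{\mu_j},$$
where $\Delta_1$ is monic with holomorphic coefficients. Its roots are the values at the remaining critical points. By (G), $\Delta_1(0;y,0)$ has finite order $K$ in $y$. This integer depends only on $F$. Put $k_*=D+K+1$.

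Now $y^{K+1}$ divides $\psi$. Characteristic polynomials and division by monic polynomials both commute with reduction modulo $y^{K+1}$. Thus
$$\Delta_1(0;y,t)\equiv\Delta_1(0;y,0)\pmod{y^{K+1}}.$$
All roots of $\Delta_1$ have modulus at most $1$ when $y$ is small. At each remaining critical point we therefore have
$$|F_t|\ge\text{const}\cdot|y|^K>0,$$
uniformly for $t\in[0,1]$. In particular $\psi/F_t$ is bounded there.

Suppose that the inequality of the lemma fails at such points for arbitrarily small $y$. The curve selection lemma gives a real analytic arc $(x(s),y(s),t(s))$ of failures with $y(0)=0$, and necessarily $x(0)=0$. Let $v(s)$ be the value of $F_t$ along the arc. Then $v'=(\partial_yF_t)\,y'+\psi\,t'$, so
$$\frac{y\,\partial_yF_t}{F_t}=\frac{v'/v-\psi t'/v}{y'/y}\longrightarrow\frac{\operatorname{ord}v}{\operatorname{ord}y}>0 .$$
This is a contradiction. ∎

The lemma shows that $f_{\mathbf k}=F_1$ has no critical point near $0$ with $y\ne0$. Its restriction to $y=0$ has only the critical point $0$. So its singularity is isolated.

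### 6.3. A common Milnor sphere

Choose a smooth function $\chi$ that vanishes on $[0,\rho^2/4]$, has positive derivative afterwards, and satisfies $\chi(\rho^2)=1$. For $0<\eta\ll\rho\ll1$ put
$$\Sigma=\{\chi(|x|^2)+|y|^2/\eta^2=1\}.$$
This is a smooth star-shaped sphere of dimension $2n+1$.

On the part $|x|\ge\rho/2$, restrict $F_t$ to the spheres on which $|x|$ and $y$ are constant. These restrictions are $C^1$-close to those of $F(\cdot,0)$, so they are regular. On the part $|x|\le\rho/2$ we have $y=\eta e^{\mathrm is}$. There, either $\partial_xF_t\ne0$, or Lemma 6.2 gives $\partial_s\arg F_t>0$, apart from its stated exception. Hence:

* $F_t$ is regular on $\Sigma$ for all $0<t\le1$;
* $F$ is regular on $\Sigma$ away from the circles $x=c_j(y)$, $|y|=\eta$.

We check, following Milnor [Mi, §4], that $f=f_{\mathbf k}$ defines its Milnor open book on $\Sigma$. We claim that at nonzero points near $0$,
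$$df=\mu\,(a\,\bar x\cdot dx+b\,\bar y\,dy),\quad a,b\ge0,\ |\mu|=1\quad\Longrightarrow\quad\operatorname{Re}(\bar\mu f)>0. \tag{5}$$
Otherwise there is an analytic arc $(x,y,\mu)(s)$ of failures with $(x,y)(0)=0$. Each of $\bar x\cdot x'$ and $\bar yy'$ is identically zero or has argument tending to $0$. Since $df\ne0$, the derivative of $f$ along the arc is nonzero, and its argument tends to $\arg\mu(0)$. The same then holds for $f$, which is a contradiction.

Now take a small smooth level set of a function of $|x|^2$ and $|y|^2$ with partial derivatives $a,b\ge0$. Its tangent space is $\ker\operatorname{Re}\alpha$, where $\alpha=a\bar x\cdot dx+b\bar y\,dy$. If $df$ is nonzero on $\ker\alpha$, then it is onto. Otherwise $df=\mu\alpha$ with $\mu\neq0$. On a tangent vector with $\alpha=\mathrm i$, (5) then gives $d\arg f=\operatorname{Re}(\mu/f)>0$.

So $f$ is regular on all such level sets. Linear interpolation of defining functions joins $\Sigma$ to a round sphere through them. We conclude that **$F_t|_\Sigma$ has Seifert form $L(f_{\mathbf k})$ for every $t\in(0,1]$.**

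### 6.4. Cutting the sphere

Let $\delta\cdot u=(\delta^{w_i}u_i)$ denote scaling with the weights of $B_{\nu_j}$. For small $\delta>0$ the sets
$$U_j=\{(c_j(y)+\delta\cdot u,\ y):|u|\le1,\ y=\eta e^{\mathrm is}\}$$
are disjoint solid tori in $\Sigma$. Let $\Sigma^{\rm out}$ be the complement of their interiors.

Fix $j$, and write $k=k_j$ and $g_s=g_{j,y}$. By (4), on $U_j$ we have
$$\delta^{-1}F_t=g_s(u)+\epsilon e^{\mathrm iks}+Z_t(u,s),\qquad\epsilon=t\eta^k/\delta .$$
Here $Z_t$ consists of terms of weight greater than $1$, and its coefficients tend uniformly to $0$ with $\delta$.

Fix $\delta$ so small that, for all $r,t\in[0,1]$ and all $s$, the polynomial $g_s+rZ_t$ is regular on $|u|=1$ and has no critical point in $0<|u|\le1$. The second condition is achieved by scaling a given point to the unit sphere, which only decreases $\delta$.

Next fix $t>0$ so small that:

* $F_{t'}$ is regular on $\Sigma^{\rm out}$ for $0\le t'\le t$;
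* for every $j$, the interval $[-\epsilon,\epsilon]$ consists of regular values of all the functions $\operatorname{Re}\bigl(e^{-\mathrm i\vartheta}(g_s+rZ_t)\bigr)$ on $|u|=1$.

Let $W=W(F_t)$, $W^{\rm out}=W\cap\Sigma^{\rm out}$ and $W_j=W\cap U_j$. The set $W\cap\partial U_j$ is homotopy equivalent to
$$\mathcal T=\{(u,s):|u|=1,\ \operatorname{Re}g_s(u)>0\}.$$
This is a bundle over the circle. Its fibre is homotopy equivalent to the Milnor fibre of $g_s$, a wedge of $(n-1)$-spheres. Its holonomy is $T^{-1}$ by Lemma 4.1. By (1) and the Wang sequence,
$$H_n(\mathcal T)=H_{n-1}(\mathcal T)=0 \tag{6}$$
with integer coefficients. The Mayer–Vietoris sequence now gives
$$H_n(W)=H_n(W^{\rm out})\oplus\bigoplus_jH_n(W_j).$$

This decomposition is orthogonal in both orders. Indeed, the transport $b^\vartheta$ can be carried out in the interior of the piece containing $b$, and an $n$-cycle in the interior of $U_j\simeq S^1$ bounds there.

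Letting $t'$ decrease from $t$ to $0$ identifies the pairing on $H_n(W^{\rm out})$ with the one defined by $F|_{\Sigma^{\rm out}}$. This is $L^{\rm out}$, and it does not involve $\mathbf k$.

### 6.5. The pairing on a solid torus

The functions $g_s+\epsilon e^{\mathrm iks}+rZ_t$, for $0\le r\le1$, are regular on $U_j$. For $u\neq0$ their $u$-derivative is nonzero, and on $u=0$ their argument is $ks$. Regularity on the boundary was arranged above. So we may compute with
$$h=g_s(u)+\epsilon e^{\mathrm iks},\qquad W_j=\{\operatorname{Re}g_s(u)+\epsilon\cos ks>0\}.$$

Let $M_s$ be the Milnor lattice of $g_s$, and put $s_l=2\pi l/k$. Parallel transport preserves Seifert forms. By Lemma 4.1 it identifies $\bigoplus_{l\in\mathbb Z/k}M_{s_l}$ with the module $S_k(M_0)$.

Cover $W_j$ by the open sets
$$V_1=W_j\cap\{\cos ks>0\},\qquad V_2=W_j\cap\{\operatorname{Re}g_s>0\}.$$
Scaling $u$ inwards retracts $V_1$ onto $k$ arcs. Scaling outwards shows that $V_2\simeq\mathcal T$. The intersection $V_1\cap V_2$ is homotopy equivalent to the disjoint union of the Milnor fibres at the $s_l$. By (6), the connecting map
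$$\partial_{MV}:H_n(W_j)\longrightarrow\bigoplus_lM_{s_l}$$
is an isomorphism.

We now construct explicit cycles. Given $a_l\in M_{s_l}$, represent its transport over $s\in[s_l,s_{l+1}]$ by a continuous family of cycles in $\{|u|=1,\ \operatorname{Re}g_s>\epsilon\}$. Cone each cycle to $u=0$ by weighted scaling. These cones sweep out an $(n+1)$-chain $C_l(a_l)$.

The boundary of this chain consists of a side in $V_2$ and two end cones in $V_1$. Put
$$\mathbf e(a)=\sum_l\partial C_l(a_l).$$
Then $\partial_{MV}\mathbf e(a)=\pm(a_l-a_{l-1})_l$. Hence $\mathbf e:S_k(M_0)\to H_n(W_j)$ is an isomorphism of modules.

To transport $\mathbf e(b)$ into $W(e^{-\mathrm i\vartheta}h)$, repeat the construction over the intervals $[s_l+\vartheta/k,\ s_{l+1}+\vartheta/k]$. Use the transported cycles $b_l^\vartheta$, chosen in $\{\operatorname{Re}(e^{-\mathrm i\vartheta}g_s)>\epsilon\}$.

Away from $u=0$, we have $\operatorname{Re}g_s>0$ on $C_l(a_l)$ and $\operatorname{Re}g_s<0$ on $\mathbf e(b)^\pi$. The cycle $\mathbf e(b)^\pi$ meets $u=0$ only at the vertices of its end cones. Thus it meets $C_l(a_l)$ only at the point $(0,s_l+\pi/k)$.

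Near that point, $\mathbf e(b)^\pi$ is, up to sign, the cone on $(b_l-b_{l-1})^\pi$ inside the slice $s=s_l+\pi/k$. The chain $C_l(a_l)$ crosses this slice in the cone on $a_l$. The intersection number of two cones in a ball is the linking number of their boundaries. Therefore
$$\operatorname{lk}\bigl(\mathbf e(a),\mathbf e(b)^\pi\bigr)=\varepsilon\sum_{l=0}^{k-1}L(a_l,\,b_l-b_{l-1}),$$
where $\varepsilon$ depends only on $n$ and the orientation conventions. Since $M_0\cong L(B_{\nu_j})$, this proves Proposition 6.1. ∎

## 7. Proofs of the theorems

**Proof of Theorem A.** First let $N=15$. Choose distinct integers $\kappa_1,\dots,\kappa_m\ge k_*$. For each $i$ choose a permutation $\pi_i$ of $\{1,\dots,m\}$ with $\pi_i(1)=i$. Let $f_i=f_{\mathbf k}$, where $k_j=\kappa_{\pi_i(r)}$ for $j\in I_r$.

Let $Y$ be the common isomorphism class in (2). By Proposition 6.1 and the additivity of $S_k$,
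$$L(f_i)\cong L^{\rm out}\oplus\bigoplus_{r=1}^m\varepsilon\,S_{\kappa_{\pi_i(r)}}(Y)\cong L^{\rm out}\oplus\bigoplus_{r=1}^m\varepsilon\,S_{\kappa_r}(Y).$$
This does not depend on $i$, so (F2) gives assertion 1.

Each $f_i$ agrees with $F$ modulo $y^{\min_r\kappa_r-D}$. This gives assertion 2 when the $\kappa_r$ are large. Since $0\in I_1$, Proposition 5.1 gives
$$\operatorname{lct}(f_i)=c+\frac{1-c}{\kappa_i},$$
which proves assertion 3 and the stated formula.

For $N>15$, add $z_1^a+\dots+z_{N-15}^a$ to every $f_i$. The Seifert forms remain isomorphic by (F1). For large $a$, (F6) shows that every threshold increases by exactly $(N-15)/a$. ∎

**Proof of Theorem B.** Take $f_1,f_2$ from the case $N=15$ of Theorem A, with thresholds $\alpha_1<\alpha_2<1$. Choose positive integers $a,b$ with
$$1-\alpha_2<b/a<1-\alpha_1,$$
and put $g_i=f_i+z_1^a+\dots+z_b^a$. Their links are isotopic by (F1) and (F2). By (F6),
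$$\tilde\alpha(g_1)=\alpha_1+b/a<1<\alpha_2+b/a=\tilde\alpha(g_2).$$
So $g_2^{-1}(0)$ is rational and $\operatorname{lct}(g_1)<1$. ∎

By [Mc, Thm. 1.1], the $m$ links in Theorem A are pairwise not embedded contactomorphic, although they are smoothly isotopic and come from germs of equal multiplicity. In particular, the contact hypothesis in McLean's theorem on thresholds cannot be weakened to smooth isotopy.
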